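\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{subsec}[theorem]{}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\gS}{\mathfrak{S}}
\DeclareMathOperator{\Br}{Br}
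\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Manin obstruction to strong approximation\\
for additive equations on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_1,\dots,X_m$ be homogeneous spaces, with connected stabilizers, of a simply connected semisimple group $G$ (not necessarily isotropic) over a number field $k$. Let $Y\subset\prod X_i$ be the variety of nonsingular solutions of a system $f_1(x_1)+\dots+f_m(x_m)=b$, where the $f_i$ are arbitrary regular maps to an affine space. Suppose that every nonzero linear combination of the equations involves sufficiently many variables. We prove that the Manin obstruction inherited from the $X_i$ is then the only obstruction to strong approximation for $Y$ away from one suitable place, and the only obstruction to the Hasse principle and to weak approximation. The number of variables depends only on $k$, on $G$, and on the number and the degree of the equations. The proof is a circle method whose variables range over an $S$-arithmetic group.
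\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

Throughout the paper $k$ is a number field and $\A$ is its ring of ad\`eles. For a place $v$ we have the completion $k_v$ and the ring $\A^{v}$ of ad\`eles away from $v$. For a finite set $T$ of places we put $k_T=\prod_{v\in T}k_v$.

The rational points of a smooth $k$-variety $Y$ are orthogonal to $\Br(Y)$ under the Manin pairing $\Br(Y)\times Y(\A)\to\Q/\Z$. A basic problem is to find varieties for which, conversely, an adelic point orthogonal to $\Br(Y)$ is a limit of rational points once a few places are ignored. For such a variety the Brauer group decides the existence of $S$-integral points on all models.

Harari \cite{H} solved this problem for torsors under semiabelian varieties, and Colliot-Th\'el\`ene and Xu \cite{CTX} solved it for homogeneous spaces of simply connected groups. Borovoi and Demarche \cite{BD} treated homogeneous spaces of arbitrary connected groups with connected stabilizers. (The results involving abelian varieties assume a finite Tate--Shafarevich group.) Later work covers certain varieties with a dense orbit \cite{Ca} and certain families of homogeneous spaces \cite{CTH}. On the other hand, the circle method deals with systems of equations in many variables, with no group action, provided that the variables range over an affine space; see \cite{Bi}, \cite{DL}, \cite{Sk}.

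Here we let the variables range over homogeneous spaces. Let $G$ be a simply connected semisimple $k$-group, let $X_1,\dots,X_m$ be homogeneous spaces of $G$, let $f_i\colon X_i\to\Aff^r$ be morphisms, and let $b\in k^r$. We denote by $Y$ the variety of nonsingular solutions of the system of $r$ equations
\begin{equation}\label{eq:system}
f_1(x_1)+\dots+f_m(x_m)=b,\qquad x_i\in X_i .
\end{equation}
The group $G^m$ does not preserve $Y$. Moreover, if $G$ is anisotropic, it has no unipotent subgroups along which one could reduce \eqref{eq:system} to polynomial equations in free variables. We show that the equations nevertheless create no new obstruction. The degree of $f_i$ is defined in \ref{subsec:degree}.

\begin{theorem}\label{thm:intro-strong}
Let $G$ be a simply connected semisimple group over a number field $k$, and let $d,r\ge1$. There is a number $m_0=m_0(k,G,d,r)$ with the following property. Consider a system \eqref{eq:system} in which the $X_i$ have connected geometric stabilizers and the $f_i$ have degree at most $d$. Assume that every nonzero linear combination of the $r$ equations involves at least $m_0$ of the variables $x_i$. Let $v_0$ be a non-real place such that all $k_{v_0}$-simple factors of $G$ are isotropic. If $y\in Y(\A)$ is orthogonal to $\Br(Y)$, then its projection to $Y(\A^{v_0})$ lies in the closure of $Y(k)$.
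\end{theorem}

Almost every place can serve as $v_0$, and $G$ may be compact at all archimedean places. For a real place $v_0$ there is a similar result under an indefiniteness condition, see Main Theorem \ref{thm:main}(b). Such a condition cannot simply be omitted, see Counter-example \ref{subsec:counter}. For rational points no distinguished place is needed.

\begin{theorem}\label{thm:intro-weak}
Let the system \eqref{eq:system} be as in Theorem \ref{thm:intro-strong}. Every point of $\prod_vY(k_v)$ orthogonal to the Brauer group of a smooth compactification of $Y$ lies in the closure of $Y(k)$ for the product topology.
\end{theorem}

Thus these varieties have the property conjectured by Colliot-Th\'el\`ene for rationally connected varieties.

\begin{remark}
Take $X_i=\Aff^2\smallsetminus\{0\}$, and let $f_i$ depend only on the first coordinate. Then \eqref{eq:system} is a classical additive system, as in Waring's problem. For an example of another kind, let $\mathcal D$ be a noncommutative central division algebra over $k$ and let $c_i\in\mathcal D^\times$. For $m$ large in terms of $\mathcal D$ and $d$ only, the nonsingular solutions of
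$$
c_1x_1^d+\dots+c_mx_m^d=b,\qquad x_i\in\SL_1(\mathcal D),
$$
satisfy strong approximation away from any non-real place that splits $\mathcal D$.
\end{remark}

We use \cite{CTX} and \cite{BD} to pass from the $X_i$ to $G$. The main work is then to prove Theorem \ref{thm:sums}: a sum of boundedly many orbits of congruence classes in an $S$-arithmetic group contains a whole congruence class of vectors. Strong approximation requires the bound to be independent of the modulus. The proof adapts two classical devices from Waring's problem, namely the diminishing ranges of Hardy and Littlewood and Vinogradov's bilinear sums (see \cite{Va}, Chapter 5). Vinogradov multiplies a sum of $d$-th powers by one more $d$-th power; we multiply a sum of points of orbits by one more element of the group. The required supply of group elements comes from adelic mixing \cite{GMO}, which rests on Clozel's proof of property $(\tau)$ \cite{Cl}.

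Exponential sums along linear random walks on real tori were estimated by sum-product methods in \cite{BFLM} and \cite{HS}. We do not use these estimates, and our argument is the same at finite and at infinite places. The local counterpart of our results is the smoothing effect of convolution of morphisms, studied by Glazer and Hendel \cite{GH}. We do not compute $m_0$, which is certainly far from optimal, and we prove nothing about systems that are not additive.

\section{Main results}

\begin{subsec}\label{subsec:degree}
From now on $G$ is a simply connected semisimple $k$-group with a fixed faithful matrix representation. All actions are on the left. We call a place $v$ \emph{isotropic} if every $k_v$-simple factor of $G$ is isotropic. Almost all places are isotropic. If $v$ is isotropic, then $G(k)$ is dense in $G(\A^v)$ (\cite{PR}, Theorem 7.12).

A morphism $f$ from a homogeneous space of $G$ to $\Aff^r$ has \emph{degree at most $d$} if, for a geometric point $x$, the coordinates of $g\mapsto f(gx)$ are polynomials of degree at most $d$ in the entries of $g$. This does not depend on $x$, and every $f$ has finite degree.
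\end{subsec}

\begin{subsec}
Given a system \eqref{eq:system}, we set $X=\prod X_i$ and $F=\sum f_i\colon X\to\Aff^r$. Thus $Y$ is the set of points of $F^{-1}(b)$ at which $F$ is smooth. The \emph{rank} of the system is the minimum, over the nonzero linear forms $\lambda$ on $k^r$, of the number of indices $i$ such that $\lambda\circ f_i$ is not constant. We write $\Br_X(Y)$ for the subgroup of $\Br(Y)$ generated by the images of the groups $\Br(X_i)$.

Let $v$ be a real place. We call $f_i$ \emph{indefinite at $v$} if every nonconstant $\R$-linear combination of $G(k_v)$-translates of the coordinates of $f_i$ is unbounded below on every $G(k_v)$-orbit in $X_i(k_v)$.
\end{subsec}

\begin{maintheorem}\label{thm:main}
Consider a system \eqref{eq:system} of degree at most $d$ in which the $X_i$ have connected geometric stabilizers. Let $v_0$ be an isotropic place. Assume that either

{\rm (a)} $v_0$ is not real, and the rank is at least a certain number $m_0(k,G,d,r)$; or

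{\rm (b)} $v_0$ is real, all the pairs $(X_i,f_i)$ are equal, $f_1$ is indefinite at $v_0$, and the rank is at least a certain number $m_0(k,G,X_1,f_1)$.

\noindent Then the closure of $Y(k)$ in $Y(\A^{v_0})$ is the projection of the set of points of $Y(\A)$ orthogonal to $\Br_X(Y)$.
\end{maintheorem}

Theorem \ref{thm:intro-strong} is contained in case (a). Note that $\Br(X_i)$ may contain transcendental classes which obstruct strong approximation for $X_i$, see \cite{BD}, 1.6.

\begin{subsec}\label{subsec:counter}
\emph{Counter-example with a definite map.}
Let $k=\Q$, $G=\SL_2$, $X_i=\Aff^2\smallsetminus\{0\}$ with coordinates $(u_i,u_i')$, and consider the equation $u_1^2+\dots+u_m^2=1$, where $m\ge 2$. The real place is isotropic, and $\Br_X(Y)$ consists of constant classes. On the open subset of $Y(\A^\infty)$ where all $u_i$ are integral, the function $u_1$ takes infinitely many values. At the rational points of this subset it takes only the values $0,\pm1$. So the conclusion of Main Theorem \ref{thm:main} fails for $v_0=\infty$, however large $m$ is.
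\end{subsec}

For weak approximation we can compare $Y$ with $X$ without any assumption on the stabilizers.

\begin{theorem}\label{thm:weak}
Consider a system \eqref{eq:system} of degree at most $d$ and of rank at least $m_0(k,G,d,r)$, the stabilizers being arbitrary. Let $T$ be a finite set of places containing the archimedean places and the places that are not isotropic. Then a point of $Y(k_T)$ lies in the closure of $Y(k)$ if and only if it lies in the closure of $X(k)$ in $X(k_T)$.
\end{theorem}

\section{Some local lemmas}\label{sec:local}

In Sections \ref{sec:local}--\ref{sec:sums} we study sums of orbits in a representation of $G$.

\begin{subsec}\label{subsec:setup}
Fix an isotropic place $v_0$ and put $k_0=k_{v_0}$. For a $k$-variety $Z$ we write $Z_0=Z(k_0)$ and $Z^0=Z(\A^{v_0})$, and we write an adelic point as $z=(z_0,z^0)$. If $v_0$ is archimedean, we use the usual absolute value on $k_0$ and set $\varpi=2$. Otherwise we use the normalized absolute value and let $\varpi$ be the inverse of a uniformizer. Set $q=|\varpi|\ge2$.

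Let $W$ be a $G$-module of dimension $e$ over $k$ with $W^G=0$, and let $V\ne0$ be a submodule. We are given a finite family of vectors $w_i\in V(k)$. For a set $I$ of indices we define
$$
s_I\colon G^I\to V,\qquad (g_i)\mapsto\sum_{i\in I}g_iw_i .
$$
A \emph{packet} is a set $P$ of at most $e$ indices such that the $w_i$, $i\in P$, generate the $G$-module $V$. A \emph{$t$-block} is a disjoint union of $t$ packets. If $v_0$ is real, we make the following assumption:
\begin{itemize}
\item[(R)] all the $w_i$ lie in one $G_0$-orbit $O\subset V_0$, and no nonzero linear form on $V_0$ is nonnegative on $O$.
\end{itemize}

By an \emph{exponent} we mean a positive number that depends only on $k$, $G$ and $W$, and on $O$ if $v_0$ is real. It does not depend on $v_0$, on $V$, on the $w_i$, or on any open set. In contrast, the constants implied in $O(\cdot)$ and $\ll$ may depend on all the data other than the parameters $n,l,R$ and the objects varying with them. There are only finitely many isomorphism classes of submodules $V$, so a dependence on the isomorphism class of $V$ is harmless.
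\end{subsec}

\begin{subsec}
Choose a minimal parabolic $k_0$-subgroup of $G$ and a maximal $k_0$-torus in it. Let $\mu$ be the sum of the coroots of the roots occurring in its unipotent radical. This cocharacter is defined over $k_0$, and it is nontrivial in every simple factor because $v_0$ is isotropic. Up to geometric conjugacy there are only finitely many possibilities for $\mu$ as $v_0$ varies. We set $a=\mu(\varpi)\in G_0$.

Decompose $V_0=\bigoplus V_j$ into irreducible modules over $k_0$. On each $V_j$ the cocharacter $\mu$ acts nontrivially with determinant $1$, so its largest weight $\beta_j$ is at least $1$. For $x\in k_0$ let $D(x)$ act on $V_j$ by $x^{\beta_j}$, and put $D=D(\varpi)$. These operators commute with $G_0$. Let $\pi$ be the projector which maps each $V_j$ onto its weight space of weight $\beta_j$ and kills the other weight spaces. Then
\begin{equation}\label{eq:limit}
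\pi\mu(x)=D(x)\pi,\qquad D^{-n}a^n=\pi+O(q^{-n}).
\end{equation}
We define
$$
\omega_I\colon G_0^I\times G_0^I\to V_0,\qquad (h,h')\mapsto\sum_{i\in I}h_i\pi h_i'w_i .
$$
This map describes the behaviour of $s_I$ at infinity.

Let $B\subset V_0$ be the product of unit balls for some norms on the $V_j$. For $n\in\Z$ set $B_n=D^nB$. We have $B_n+B_n\subset B_{n+1}$ and $\vol(B_n)=q^{\kappa n}\vol(B)$ for some $\kappa>0$. The numbers $\beta_j$ and $\kappa$ take only finitely many values as $v_0$ and $V$ vary.
\end{subsec}

\begin{lemma}\label{lem:generic}
For a packet $P$, the images of $s_P$ and of $\omega_P$ lie in no affine hyperplane. For an $e$-block $I$, the maps $s_I$ and $\omega_I$ are smooth on dense Zariski open subsets.
\end{lemma}

\begin{proof}
Since $V$ has no trivial constituent, a constant matrix coefficient of $V$ is zero. A linear form which is constant on the image of $s_P$ is constant on each orbit $Gw_i$, $i\in P$. Hence it vanishes on these orbits, and so on $V$. Similarly, a linear form which is constant on the image of $\omega_P$ vanishes on the submodule generated by $\pi V_0$, which is $V_0$.

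We are in characteristic $0$. So, given a proper linear subspace, the differential of $s_P$ (or of $\omega_P$) at a general point has image not contained in this subspace. Adding the packets one at a time, we increase the rank of the differential until it equals $\dim V\le e$.
\end{proof}

\begin{lemma}\label{lem:zero}
There is an exponent $t_1$ such that every $t_1$-block contains a subset $I'$ for which $\omega_{I'}$ vanishes at some $k_0$-point where it is smooth.
\end{lemma}

\begin{proof}
Suppose that $v_0$ is not real. By Brauer's theorem \cite{Br}, there is an exponent $N$ such that any $e$ forms of degrees between $1$ and $\max\beta_j$ in $N$ variables have a nontrivial common zero over $k_0$. Indeed, Brauer's bound depends only on the corresponding bounds for single diagonal forms, and for $v_0\nmid\beta$ a diagonal form of degree $\beta$ in more than $\beta^2$ variables is isotropic. Take $N$ disjoint $e$-blocks $I_\alpha$, and let $y_\alpha$ be the value of $\omega_{I_\alpha}$ at a $k_0$-point where it is smooth. The system $\sum_\alpha D(x_\alpha)y_\alpha=0$ has a nontrivial solution $(x_\alpha)$. Let $I'$ be the union of the $I_\alpha$ with $x_\alpha\ne0$. By \eqref{eq:limit}, replacing $h_i'$ by $\mu(x_\alpha)h_i'$ for all $i\in I_\alpha$ multiplies $\omega_{I_\alpha}$ by $D(x_\alpha)$. This gives the required point.

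Suppose that $v_0$ is real. By (R), all the maps $\omega_{\{i\}}$ agree up to a translation of $h'$, and they have the same image $G_0\pi O$. If a linear form $\lambda$ is nonnegative on this image, then $\lambda h\pi=0$ for all $h\in G_0$ by (R), whence $\lambda=0$. So the convex cone generated by $G_0\pi O$ is $V_0$. The values of a sum of $e$ of our maps at points where it is smooth form a nonempty open set. This set contains a vector $y=-\sum_j(n_j/N)z_j$ with $z_j\in G_0\pi O$ and with integers $n_j\ge0$, $N\ge1$. The relation $Ny+\sum n_jz_j=0$ gives the required point, with $t_1=Ne+\sum n_j$.
\end{proof}

\begin{corollary}\label{cor:local}
If $I$ is a $t_1$-block, then every $y\in V_0$ is the value of $s_I$ at a $k_0$-point where $s_I$ is smooth.
\end{corollary}

\begin{proof}
Fixing the other coordinates, we may replace $I$ by $I'$. By \eqref{eq:limit}, the maps $(h,h')\mapsto D^{-n}\sum h_ia^nh_i'w_i$ converge coefficientwise to $\omega_{I'}$. By the implicit function theorem, for large $n$ they take the small value $D^{-n}y$ at a point where they are smooth.
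\end{proof}

\begin{subsec}
Let $\psi=\prod\psi_v$ be the standard character of $\A_\Q/\Q$ composed with the trace. We choose a basis of $V$. For almost all $v$ the group $G$ has a semisimple model over the ring of integers $\sO_v$, acting on $V(\sO_v)$. We denote the residue field by $\F_v$. For a finite measure $\sigma$ on $V_0$, $V^0$ or $V(\A)$ we put $\widehat\sigma(\xi)=\int\psi(\langle\xi,u\rangle)\,d\sigma(u)$, where $\xi$ is a point of the dual space $V^*$.

For $R\ge1$ let $H(R)\subset V^{*0}$ be the set of those $\eta$ which have norm at most $R$ at each archimedean place $v\neq v_0$, and for which some integer $1\le Q\le R$ makes $Q\eta_v$ integral at all finite places $v\neq v_0$. Then $\vol H(R)\ll R^A$ for some exponent $A$.
\end{subsec}

\begin{lemma}\label{lem:hua}
There is an exponent $c$ with the following property. Let $P$ be a packet. For almost all primes $p$, for all $v\mid p$, and for all $\eta\in V^*(k_v)$ with exact denominator $p^j$, $j\ge1$, we have
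$$
\Bigl|\int_{G(\sO_v)^P}\psi_v(\langle\eta,s_P(g)\rangle)\,dg\Bigr|\le p^{-cj},
$$
where $dg$ is the Haar probability measure.
\end{lemma}

\begin{proof}
For large $p$ the place $v$ is unramified, and $G$ has opposite Borel subgroups over $\sO_v$. The exponential map identifies their unipotent radicals $U^\pm$ with affine spaces, and in these coordinates $U^\pm$ act on $V$ by polynomials of degree less than $e$. The subgroups $U^\pm$ generate the geometric special fibre of $G$, so a product of $\dim G$ copies of $U^+U^-$ is dense in it. We obtain an $\sO_v$-morphism $u$ from an affine space to $G^P$ which is dominant on the special fibre, and such that $z\mapsto s_P(gu(z))$ has degree at most an exponent $\beta$ for every $g$.

For almost all $v$ the image of $s_P$ modulo $v$ lies in no affine hyperplane, by Lemma \ref{lem:generic}. Hence for every $g\in G(\sO_v)^P$ the polynomial $p^j\langle\eta,s_P(gu(z))\rangle$ is integral and is nonconstant modulo $v$. Its trace to $\Z_p$, as a polynomial in the $\Z_p$-coordinates of $z$, is then nonconstant modulo $p$. As $p>\beta$, there is an integral direction on which the leading form of its reduction does not vanish. On every integral line in this direction we get a polynomial in one variable which is nonconstant modulo $p$. By Hua's estimate (\cite{Va}, Theorem 7.1), the mean of our character over such a line is at most $C(\beta)p^{-j/(2\beta)}$. We average over the lines and over $g$, and use the invariance of $dg$. For large $p$ we obtain the lemma with $c=1/(4\beta)$.
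\end{proof}

\begin{corollary}\label{cor:integral}
There is an exponent $t_2$ such that, for every $t_2$-block $I$ and almost all $v$, every vector of $V(\sO_v)$ equals $s_I(g)$ for some $g\in G(\sO_v)^I$ at whose reduction $s_I$ is smooth.
\end{corollary}

\begin{proof}
Let $ct>e[k:\Q]$. For a $t$-block, Lemma \ref{lem:hua} shows that the distribution of the sum in $V(\F_v)$ has all its nontrivial Fourier coefficients smaller than $1/\#V(\F_v)$ in absolute value. So the sum takes every value. We add an $e$-block, together with a $k$-point at which its sum map is smooth. For almost all $v$ this map is smooth at the reduction of that point, and Hensel's lemma applies.
\end{proof}

\begin{lemma}\label{lem:series}
For every exponent $A$ there is an exponent $t_3(A)$ with the following property. Let $I$ be a $t_3(A)$-block and let $U_i\subset G^0$, $i\in I$, be nonempty open sets. Then there are nonnegative functions $\chi_i\in C_c^\infty(U_i)$ of integral $1$ such that the image $\sigma$ of $\prod\chi_i(g_i)\,dg_i$ under $s_I$ satisfies
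$$
\int_{V^{*0}\smallsetminus H(R)}|\widehat\sigma(\eta)|\,d\eta\ll R^{-A}.
$$
In particular $\sigma$ has a continuous density $\gS\ge0$ on $V^0$.
\end{lemma}

\begin{proof}
Let $I$ be a $t$-block, $t\ge e$. Let $T$ consist of the archimedean places and of all places above a large finite set of primes; in particular $v_0\in T$. We take $\chi_i=\prod_v\chi_{i,v}$, with $\chi_{i,v}$ the characteristic function of $G(\sO_v)$ for $v\notin T$. For $v\in T\smallsetminus\{v_0\}$ we choose the supports so that $s_I$ is smooth on their product. Then the factor of $\sigma$ at $T\smallsetminus\{v_0\}$ has a smooth compactly supported density. Its Fourier transform decreases rapidly at the archimedean places and has compact support at the finite ones.

By Lemma \ref{lem:hua}, the other factor of $\widehat\sigma$ is at most $Q^{-ct}$ on the set of vectors with exact denominator $Q$. This set has volume $O(Q^{e[k:\Q]})$. It suffices to take $ct>A+e[k:\Q]+1$.
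\end{proof}

\section{Equidistribution}

\begin{subsec}
We normalize the Haar measure on $G(\A)$ so that $G(k)$ has covolume $1$. For $n\ge0$ define a measure $\Lambda_n$ on $G(\A)\times G(\A)$ by
$$
\Lambda_n(\Psi)=\sum_{\gamma\in G(k)}\int_{G(\A)}\Psi(x,\gamma^{-1}xa^n)\,dx .
$$
If $(x,y)$ lies in its support, then $\gamma=xa^ny^{-1}$ belongs to $G(k)$, and
$$
\gamma_0=x_0a^ny_0^{-1},\qquad \gamma^0=x^0(y^0)^{-1}.
$$
We say that a function has \emph{level} $N$ if, in each variable, it is right invariant under the principal congruence subgroup of level $N$ of the finite adelic group. We call $\Psi$ \emph{$R$-regular} if $|\Psi|\le1$, if $\Psi$ is $R$-Lipschitz in the archimedean variables, and if it has some level $N\le R$.
\end{subsec}

The next proposition is a standard consequence of property $(\tau)$. We recall the argument because we need the exponents to be uniform.

\begin{proposition}\label{prop:mixing}
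There are exponents $\delta$ and $A_0$ such that, for $R$-regular functions $\Psi$ supported in a fixed compact set,
$$
\Lambda_n(\Psi)=\iint\Psi(x,y)\,dx\,dy+O(R^{A_0}q^{-\delta n}).
$$
\end{proposition}

\begin{proof}
Write $G=\prod R_{k_j/k}G_j$ with $G_j$ absolutely almost simple. The orthogonal complement of the constants in $L^2(G(k)\backslash G(\A))$ is a finite sum of invariant subspaces. Each of them is, for some $j$, a multiple of the analogous space for $G_j$. Let $u$ be a place of $k_j$ above $v_0$, so that $G'=G_j(k_{j,u})$ is a direct factor of $G_0$. By \cite{GMO}, Theorem 1.11, a dense set of vectors of our subspace has matrix coefficients in $L^p(G')$, where the integer $p$ does not depend on $u$. By \cite{CHH}, vectors $\phi_1,\phi_2$ that are finite under a good maximal compact subgroup $K'$ of $G'$ therefore satisfy
$$
|\langle g\phi_1,\phi_2\rangle|\le
(\dim\langle K'\phi_1\rangle\dim\langle K'\phi_2\rangle)^{1/2}\,
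\Xi(g)^{1/p}\,\|\phi_1\|\,\|\phi_2\|\qquad(g\in G').
$$
Here $\Xi$ is the Harish-Chandra function, whose value at the $G'$-component of $a^n$ is $O(q^{-n/4})$. The other components of $a^n$ act unitarily and commute with $G'$.

Now $\Lambda_n(\phi_1\otimes\phi_2)$ is a matrix coefficient of $a^n$ for the periodizations of $\phi_1$ and $\phi_2$. Summing over $K'$-types when $v_0$ is archimedean, we find exponents $c,A$ such that
$$
\Lambda_n(\phi_1\otimes\phi_2)=\int\phi_1\int\phi_2
+O\bigl(q^{-cn}N^A\|\phi_1\|_{C^A}\|\phi_2\|_{C^A}\bigr)
$$
for smooth $\phi_1,\phi_2$ of level $N$ supported in a fixed compact set. A partition of unity of level $N$ and of archimedean mesh $\rho$ approximates $\Psi$, within $O(R\rho)$, by a combination of such products. The total error is $O(R\rho+(R/\rho)^{A'}q^{-cn})$ for an exponent $A'$. We take $\rho=q^{-\delta n}$ with $\delta=c/(A'+1)$.
\end{proof}

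We say that $\gamma\in G(k)$ has \emph{size $n$} if $\gamma_0\in\sK a^n\sK$ for a compact set $\sK$ independent of $n$. In that case $\gamma_0B_j\subset B_{j+n+O(1)}$ for all $j$, by \eqref{eq:limit}.

\begin{corollary}\label{cor:mixing}
After decreasing the exponent $\delta\le1$, the following hold for every nonempty open set $U\subset G^0$ and all large $n$.

{\rm (i)} For $h,h'$ in a fixed compact subset of $G_0$, there is $\gamma\in G(k)$ with $\gamma^0\in U$ and $\gamma_0=\tilde ha^n\tilde h'$, where $\tilde h-h$ and $\tilde h'-h'$ are $O(q^{-\delta n})$.

{\rm (ii)} Let $\gp$ be a prime of $k$ of norm at most $q^{\delta n}$, outside a finite set depending on $U$. Then every element of $G(\F_\gp)$ is the reduction of some $\gamma\in G(k)$ of size $n$ with $\gamma^0\in U$.

{\rm (iii)} Let $\chi\in C^\infty_c(U)$ be nonnegative of integral $1$, and let $w\in V(k)$. There is a finitely supported probability measure $\tau_n$ on the set of $\gamma\in G(k)$ of size $n$ with $\gamma^0\in U$, such that for $\eta\in H(R)$
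$$
\sum_\gamma\tau_n(\gamma)\,\psi(\langle\eta,\gamma^0w\rangle)
=\int_{G^0}\chi(g)\,\psi(\langle\eta,gw\rangle)\,dg+O(R^{A_0}q^{-\delta n}).
$$
\end{corollary}

\begin{proof}
Consider (i) and (ii) with a small exponent $\delta'$ in place of $\delta$. The required conditions on $\gamma=xa^ny^{-1}$ hold on the support of a nonnegative $R$-regular function $\Psi$, supported in a fixed compact set, with $R\ll q^{A\delta'n}$ and $\iint\Psi\gg q^{-A\delta'n}$. Here $A$ is an exponent independent of $\delta'$. For $\delta'$ small enough, Proposition \ref{prop:mixing} gives $\Lambda_n(\Psi)>0$.

For (iii), take nonnegative $\phi\in C_c^\infty(G_0)$ and $\phi'\in C^\infty_c(G(\A))$ of integral $1$, and put $\Psi(x,y)=\phi(x_0)\phi'(y)\chi(x^0(y^0)^{-1})$. Let $\tau_n$ be the image of $\Psi\Lambda_n/\Lambda_n(\Psi)$ under $(x,y)\mapsto xa^ny^{-1}$. We apply the proposition to $\Psi$ and to $\Psi\cdot\psi(\langle\eta,x^0(y^0)^{-1}w\rangle)$. The latter is a bounded multiple of an $O(R)$-regular function.
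\end{proof}

We can now carry out the method of diminishing ranges. Given open sets $U_i\subset G^0$, we write
$$
\Sigma(I)=\Bigl\{\sum_{i\in I}\gamma_iw_i\ :\ \gamma_i\in G(k),\ \gamma_i^0\in U_i\Bigr\}\subset V(k).
$$

\begin{proposition}\label{prop:ranges}
For every exponent $\varepsilon<1$ there is an exponent $t_4(\varepsilon)$ with the following property. Let $I$ be a $t_4(\varepsilon)$-block and let the $U_i$ be nonempty open sets. If $n$ is large, then for every $y\in B_n$ there is $u\in\Sigma(I)$ with $u_0-y\in B_{\lfloor\varepsilon n\rfloor}$.
\end{proposition}

\begin{proof}
First let $I$ be a $t_1$-block, with $I'$ as in Lemma \ref{lem:zero}. The image under $\omega_{I'}$ of some compact set contains $B_{-c}$ for some integer $c$. So $D^{-n-c}y=\omega_{I'}(h,h')$ with $(h,h')$ bounded. For $i\in I'$ choose $\gamma_i$ by Corollary \ref{cor:mixing}(i), applied to $h_i,h_i'$ and $n+c$. For the other $i$ take any fixed $\gamma_i\in G(k)$ with $\gamma_i^0\in U_i$. By \eqref{eq:limit}, the sum $u=\sum\gamma_iw_i$ satisfies $D^{-n-c}(u_0-y)=O(q^{-\delta n})$. Hence, for large $n$,
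$$
u_0-y\in B_{\lfloor(1-\delta_1)n\rfloor},\qquad\delta_1=\delta/(2\max\beta_j).
$$
We repeat this with a new $t_1$-block, applied to $y-u_0$, and so on. After $j$ steps, where $(1-\delta_1)^j\le\varepsilon$, we are done.
\end{proof}

\section{A bilinear estimate}

\begin{subsec}
The dual of the discrete group $V(k)$ is the compact group $\T=V^*(\A)/V^*(k)$. We choose Haar measures on $V_0^*$ and $V^{*0}$ so that $\T$ has volume $1$, and we use the dual measures on $V_0$ and $V^0$. Let $B^*\subset V_0^*$ be the product of unit balls in the $V_j^*$, and set $B_n^*=({}^tD)^{-n}B^*$. Then $\vol B_n^*\ll q^{-\kappa n}$, and
\begin{equation}\label{eq:pairing}
\langle\theta,u\rangle=O(q^{j-n})\qquad\text{for }\theta\in B^*_n,\ u\in B_j,\ j\le n .
\end{equation}
By the product formula, there is an exponent $A$ such that
\begin{equation}\label{eq:inject}
B_n^*\times H(R)\to\T\quad\text{is injective if $R$ is large and }q^n\ge R^{A}.
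\end{equation}
\end{subsec}

The following proposition takes the place of Weyl's inequality.

\begin{proposition}\label{prop:bilinear}
There are exponents $c_1$ and $A_1\in\Z$ with the following property. Let $U\subset G^0$ be a relatively compact open neighbourhood of $1$, and let $C\subset V^0$ be compact. For every large $l$ there is a finite set $\Gamma\subset G(k)$ of elements $\gamma$ of size $l$ with $\gamma^0\in U$, for which the following holds. Let $n\ge0$, and let
$$
E\subset V(k)\cap(B_{n+1}\times C),\qquad \#E\ge q^{\kappa n-c_1l}.
$$
Let $\nu$ be the distribution of $\gamma u$ for $(\gamma,u)$ uniform in $\Gamma\times E$. Then $\widehat\nu(\xi)\ll q^{-c_1l/2}$ for every $\xi\in\T$ outside the image of $B^*_{n-A_1l}\times H(q^{A_1l})$.
\end{proposition}

\begin{proof}
Put $c_1=\delta/3$ and choose a prime $\gp$ with $q^{2c_1l}\le N\gp\le q^{3c_1l}$. By Corollary \ref{cor:mixing}(ii) we can choose $\Gamma$ so that it maps bijectively onto $G(\F_\gp)$.

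Take a Schwartz--Bruhat function $\phi\ge0$ on $V(\A)$ with $\phi\ge1$ on $B_1\times C$, whose Fourier transform is supported in a compact set $B^*_{-c}\times C^*$. The Cauchy--Schwarz inequality gives
$$
|\widehat\nu(\xi)|^2\le\frac1{\#E\,(\#\Gamma)^2}\sum_{\gamma,\gamma'\in\Gamma}\ \sum_{u\in V(k)}
\phi(D^{-n}u_0,u^0)\,\psi\bigl(\langle{}^t(\gamma-\gamma')\xi,u\rangle\bigr).
$$
By Poisson summation the inner sum is $O(q^{\kappa n})$, and it vanishes unless
\begin{equation}\label{eq:close}
{}^t(\gamma-\gamma')\xi\in(B^*_{n-c}\times C^*)+V^*(k).
\end{equation}
Thus $|\widehat\nu(\xi)|^2\ll q^{c_1l}\vartheta$, where $\vartheta$ is the proportion of pairs satisfying \eqref{eq:close}.

Let $\sE\subset\End(V)$ be the linear span of the image of $G$. Since constant matrix coefficients vanish, this image lies in no affine hyperplane of $\sE$. The same holds modulo $\gp$ for large $l$. By the Lang--Weil estimates there is a constant $C_1$ such that any affine hyperplane of $\sE(\F_\gp)$ contains the images of a proportion at most $C_1/N\gp$ of the elements of $G(\F_\gp)$. If $\vartheta\le C_1/N\gp$, we obtain the asserted bound for $\widehat\nu(\xi)$.

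Suppose that $\vartheta>C_1/N\gp$. Then for some $\gamma'$ the elements $\gamma$ satisfying \eqref{eq:close} form a proportion greater than $C_1/N\gp$ of $\Gamma$. The corresponding differences $\gamma-\gamma'$ span $\sE$ modulo $\gp$, hence they span $\sE$. Choose a basis $\gamma_j-\gamma'$ among them and write
$$
1=\sum_jx_j(\gamma_j-\gamma'),\qquad x_j\in k .
$$
The elements of $\Gamma$ stay in a compact set away from $v_0$ and have size $l$. By Cramer's rule there is an exponent $A$ such that the $x_j$ have a common denominator $O(q^{Al})$ in $\Z$, and have absolute values $O(q^{Al})$ at $v_0$ and at the archimedean places. By \eqref{eq:close},
$$
\xi=\sum_jx_j\,{}^t(\gamma_j-\gamma')\xi\ \in\ \sum_jx_j(B^*_{n-c}\times C^*)+V^*(k).
$$
For a suitable exponent $A_1$ and large $l$, the last sum of sets is contained in $B^*_{n-A_1l}\times H(q^{A_1l})$.
\end{proof}

\section{Sums of orbits}\label{sec:sums}

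\begin{theorem}\label{thm:sums}
In the situation of \ref{subsec:setup}, there is an exponent $t_0$ with the following property. For every $t_0$-block $I$ and all nonempty open sets $U_i\subset G^0$, there is a nonempty open set $\sW\subset V^0$ such that $\Sigma(I)$ contains every $y\in V(k)$ with $y^0\in\sW$.
\end{theorem}

We use three groups of variables. The large variables control the minor arcs. The small variables produce the singular series. Together they represent all the rational vectors in a large box, whose position at $v_0$ we do not know. The third group moves this box to the vector that we want to represent.

\begin{subsec}\label{subsec:exponents}
\emph{Proof of Theorem \ref{thm:sums}: Choice of the exponents.}
The integer $l$ will tend to infinity. We put $n=Nl$, with $N$ chosen below, and
$$
\Delta=q^{-\kappa(n+l)},\qquad H=H(q^{A_1l}),\qquad \gM=B^*_{n-A_1l}\times H .
$$
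We choose the following exponents in the order listed. All except $\varepsilon$ are integers.
\begin{itemize}
\item[(1)] $A_2$ is such that $\vol\gM\ll\Delta q^{A_2l}$. It does not depend on $N$.
\item[(2)] $A_3=A_1+A_2+1$, and we put $n'=n-A_3l$.
\item[(3)] $A_4\ge\kappa(A_3+1)+1$.
\item[(4)] $A_5$ satisfies $\delta A_5\ge A_0A_1+A_2+1$.
\item[(5)] $N\ge\max(A_3+A_5,\,2A_3)$, and $N$ is so large that $B^*_{n'}\times H$ injects into $\T$ for large $l$, see \eqref{eq:inject}.
\item[(6)] $\varepsilon<1$ satisfies $\kappa\varepsilon N\le c_1$.
\item[(7)] $J$ satisfies $Jc_1/2\ge\kappa(N+1)+1$.
\end{itemize}
Set $t_0=t_3(A_4)+Jt_4(\varepsilon)+t_4(1/5)$. Accordingly we split $I$ into a $t_3(A_4)$-block $I'$, into $t_4(\varepsilon)$-blocks $I_1,\dots,I_J$, and a $t_4(1/5)$-block $I''$.
\end{subsec}

\begin{subsec}
\emph{Proof of Theorem \ref{thm:sums}: Construction of the measures.}
Apply Lemma \ref{lem:series} to $I'$. We obtain functions $\chi_i$ and a measure $\sigma$ with continuous density $\gS$, and
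\begin{equation}\label{eq:tail}
\int_{V^{*0}\smallsetminus H}|\widehat\sigma|\ll q^{-A_4l}.
\end{equation}
Let the $\gamma_i$, $i\in I'$, be independent and distributed as in Corollary \ref{cor:mixing}(iii), with the functions $\chi_i$ and with size $A_5l$. Let $\tau$ be the distribution of $\sum\gamma_iw_i$. It is supported in $\Sigma(I')$, on vectors $u$ with $u_0\in B_{A_5l+O(1)}$. By \eqref{eq:pairing} and conditions (4) and (5) of \ref{subsec:exponents},
\begin{equation}\label{eq:small}
\widehat\tau(\theta,\eta)=\widehat\sigma(\eta)+O(q^{-(A_2+1)l})\qquad\text{for }(\theta,\eta)\in\gM .
\end{equation}

Choose $z\in V^0$ and a symmetric open neighbourhood $\sN$ of $0$ such that $\gS$ is bounded below by a positive constant on $z+\sN+\sN+\sN$. For $i\notin I'$ choose small relatively compact open sets $U_i'\subset U_i$, and choose a small relatively compact open neighbourhood $U$ of $1$ with $UU_i'\subset U_i$. We write $\Sigma'$ for the sets of sums formed with the $U_i'$. By continuity we may assume that, for some $z',z''\in V^0$,
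\begin{equation}\label{eq:shrink}
U\Sigma'(I_1)^0+\dots+U\Sigma'(I_J)^0\subset z'+\sN,\qquad
\Sigma'(I'')^0\subset z''+\sN .
\end{equation}
None of these choices depends on $l$. We shall prove the theorem with
$$
\sW=z+z'+z''+\sN .
$$

Let $E_j$ be the set of $u\in\Sigma'(I_j)$ with $u_0\in B_{n+1}$. By Proposition \ref{prop:ranges}, the sets $u_0+B_{\lfloor\varepsilon n\rfloor}$, $u\in E_j$, cover $B_n$. Hence $\#E_j\ge q^{\kappa(1-\varepsilon)n}\ge q^{\kappa n-c_1l}$. Let $\nu_j$ be the measure attached to $E_j$ and $U$ by Proposition \ref{prop:bilinear}, and put $\nu=\nu_1*\dots*\nu_J$. Since $\gamma\sum\gamma_iw_i=\sum(\gamma\gamma_i)w_i$, the measure $\nu$ is supported in $\Sigma(I_1\cup\dots\cup I_J)$. Every $u$ in its support satisfies $u_0\in B_{n+l+O(1)}$ and $u^0\in z'+\sN$. By the choice of $J$,
\begin{equation}\label{eq:minor}
\widehat\nu(\xi)\ll\Delta q^{-l}\qquad\text{for $\xi\in\T$ outside the image of }\gM .
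\end{equation}
\end{subsec}

\begin{subsec}
\emph{Proof of Theorem \ref{thm:sums}: The major arcs.}
Fix a Schwartz--Bruhat function $K\ge0$ on $V_0$ of integral $1$, with $K(0)>0$ and with $\widehat K$ supported in $B^*$. Put $K_l(y)=q^{-\kappa n'}K(D^{-n'}y)$. Then $|\widehat K_l|\le1$, the function $\widehat K_l$ is supported in $B^*_{n'}$, and
\begin{equation}\label{eq:kernel}
\widehat K_l(\theta)=1+O(q^{-(A_2+1)l})\qquad\text{for }\theta\in B^*_{n-A_1l}.
\end{equation}
We claim that, uniformly in $y\in V(k)$,
\begin{equation}\label{eq:formula}
(\nu*\tau)(y)=\sum_u\nu(u)\,K_l(y_0-u_0)\,\gS(y^0-u^0)+O(\Delta q^{-l}).
\end{equation}
By Fourier inversion, the left-hand side and the sum on the right are equal to
$$
\int_\T\widehat\nu(\xi)\widehat\tau(\xi)\psi(-\langle\xi,y\rangle)\,d\xi
\quad\text{and}\quad
\int_{V^*(\A)}\widehat\nu(\xi)\widehat K_l(\theta)\widehat\sigma(\eta)\psi(-\langle\xi,y\rangle)\,d\xi
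$$
respectively, where $\xi=(\theta,\eta)$. The set $\gM$ injects into $\T$. By \eqref{eq:small} and \eqref{eq:kernel}, its contributions to the two integrals differ by $O(q^{-(A_2+1)l}\vol\gM)=O(\Delta q^{-l})$. The rest of the first integral is $O(\Delta q^{-l})$ by \eqref{eq:minor}.

In the second integral we may assume that $\theta\in B^*_{n'}$. As $B^*_{n'}\times H$ injects into $\T$, the set $(B^*_{n'}\times H)\smallsetminus\gM$ has volume at most $1$, and \eqref{eq:minor} holds on it. Finally, by \eqref{eq:tail}, the region $\eta\notin H$ contributes $O(q^{-\kappa n'-A_4l})=O(\Delta q^{-l})$. This proves \eqref{eq:formula}.
\end{subsec}

\begin{subsec}
\emph{Proof of Theorem \ref{thm:sums}: Conclusion.}
Choose an integer $c$ with $K\ge K(0)/2$ on $B_{1-c}$. The set $B_{n+l+O(1)}$ is covered by $O(q^{\kappa(n+l-n')})$ translates of $B_{n'-c}$. So there is $y_*\in B_{n+l+O(1)}$, depending on $l$, such that the vectors $u$ with $u_0\in y_*+B_{n'-c}$ have $\nu$-measure $\gg q^{\kappa n'}\Delta$. Suppose that $y'\in V(k)$ satisfies
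\begin{equation}\label{eq:box}
y'_0\in y_*+B_{n'-c},\qquad y'^0\in z+z'+\sN+\sN .
\end{equation}
All terms of the sum in \eqref{eq:formula} for $y'$ are nonnegative, and these vectors $u$ contribute $\gg\Delta$. Hence, for large $l$, every such $y'$ lies in the support of $\nu*\tau$, and so in $\Sigma(I\smallsetminus I'')$.

Now fix $y\in V(k)$ with $y^0\in\sW$. For large $l$ we have $y_0-y_*\in B_{2n}$. By Proposition \ref{prop:ranges} there is $u\in\Sigma'(I'')$ with $y_0-u_0\in y_*+B_{\lfloor2n/5\rfloor}$. Since $n'\ge n/2$, and by \eqref{eq:shrink}, the vector $y'=y-u$ satisfies \eqref{eq:box} for large $l$. Thus $y\in\Sigma(I)$. \qed
\end{subsec}

\section{Proof of the main theorem}

We need the following result on homogeneous spaces.

\begin{proposition}\label{prop:orbits}
Let $X'$ be a homogeneous space of $G$ with connected geometric stabilizers. The orbits of $G(\A)$ in $X'(\A)$ are open, and the set of points orthogonal to $\Br(X')$ is $G(\A)\,X'(k)$.
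\end{proposition}

\begin{proof}
The orbits are open by Lang's theorem and Hensel's lemma; the same is true over $\A^{v_0}$. If some adelic point is orthogonal to $\Br(X')$, then $X'$ has a $k$-point by \cite{B96}. The second assertion now follows from \cite{CTX}, Theorems 3.3 and 3.7(b); see \cite{BD}, Theorem 6.1 and its proof.
\end{proof}

\begin{subsec}\label{subsec:linear}
\emph{Reduction to a representation.}
Let $G$ act by right translations on the space of polynomial functions of degree at most $d$ on $G$. This space is the direct sum of the constants and of a module $W'$ without invariants. Put $W=W'^{\,r}$, and let $L\colon W\to k^r$ be evaluation at $1$. The module $W$ depends only on $G$, $d$ and $r$.

Suppose that points $x_i\in X_i(k)$ are given. Write the function $g\mapsto f_i(gx_i)$ as the sum of a constant $b_i$ and of an element $w_i\in W$, so that $f_i(gx_i)=b_i+L(gw_i)$. For a set $I$ of indices put $\Phi_I(g)=\sum_{i\in I}L(g_iw_i)$. We write $\Phi$ for the sum over all indices, and we put $b'=b-\sum b_i$. The morphism
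$$
G^m\to X,\qquad (g_i)\mapsto(g_ix_i)
$$
is smooth. So the preimage of $Y$ is the variety $Z$ of points of $\Phi^{-1}(b')$ at which $\Phi$ is smooth.
\end{subsec}

\begin{lemma}\label{lem:packets}
If the rank is at least $e^2t$, where $e=\dim W$, then there is a submodule $V\subset W$ with $L(V)=k^r$ which admits $t$ disjoint packets.
\end{lemma}

\begin{proof}
Let $V^{(1)}$ be the module generated by all the $w_i$. Remove a set of at most $e$ indices which generates it, let $V^{(2)}$ be the module generated by the remaining vectors, and continue. For $j\le et$, fewer than $e^2t$ indices have been removed before $V^{(j)}$ is defined. If $\lambda\circ f_i$ is not constant, then $\lambda\circ L$ does not vanish on the module generated by $w_i$. Hence $L(V^{(j)})=k^r$. The decreasing sequence $V^{(1)},\dots,V^{(et)}$ of nonzero modules takes at most $e$ values, so one value occurs at least $t$ times.
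\end{proof}

\begin{theorem}\label{thm:group}
Assume {\rm (a)} or {\rm (b)} of Main Theorem \ref{thm:main}, with $m_0$ sufficiently large; the stabilizers may be arbitrary. Then, for all $x_i\in X_i(k)$, the set $Z(k)$ is dense in $Z(\A^{v_0})$.
\end{theorem}

\begin{proof}
Put $t=t_0+t_1+t_2+2e+r$. In case (a) we take $m_0=e^2t$, and Lemma \ref{lem:packets} gives a module $V$ with $t$ disjoint packets. This $m_0$ depends only on $k,G,d,r$.

In case (b), the construction of \ref{subsec:linear} defines an equivariant morphism $w\colon X_1\to W$ with $w_i=w(x_i)$. Let $V$ be the span of its image. Every $w_i$ generates $V$, and $L(V)=k^r$ because the rank is positive. A nonzero linear form on $V_0$ pulls back to a nonconstant function on $X_1$. Up to an additive constant, this function is a linear combination of translates of the coordinates of $f_1$. As $f_1$ is indefinite, the image $O$ of any $G_0$-orbit in $X_1(k_0)$ is as in (R). There are finitely many such orbits. So for large $m$ one of them contains $t$ of the points $x_i$, and these give $t$ packets of one element each.

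In both cases we split the set of all indices as $I_1\sqcup I_2\sqcup I_3$. Here $I_1$ is a $t_0$-block, $I_2$ is an $e$-block, and $I_3$ contains at least $t_2+e+r$ disjoint packets.

Let $(g_v)\in Z(\A^{v_0})$. Let $T$ be a large finite set of places, containing $v_0$, the archimedean places, and at least one place different from $v_0$. We may assume that for $v\notin T$ all the data are integral, that $L(V(\sO_v))=\sO_v^r$, and that Corollary \ref{cor:integral} holds for a $t_2$-block in $I_3$. We have to find $\gamma\in G(k)^m$ with $\Phi(\gamma)=b'$ which is close to $g_v$ for $v\in T\smallsetminus\{v_0\}$, and which for every $v\notin T$ is integral, with $\Phi$ smooth at its reduction.

\emph{Step 1.} Let $v\in T\smallsetminus\{v_0\}$. There is a set $I$ of at most $r$ indices such that $\Phi_I$ is smooth at $g_v$. The set $I_3$ contains an $e$-block disjoint from $I$. By Lemma \ref{lem:generic} we can move the coordinates in this block slightly so that $\Phi_{I_3}$ becomes smooth, and then restore the equation by means of the coordinates in $I$. So we may assume that $\Phi_{I_3}$ is smooth at $g_v$.

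Choose a small neighbourhood $\prod U_{i,v}$ of $g_v$ on which $\Phi$ is smooth. After shrinking the $U_{i,v}$ for $i\in I_1\cup I_2$, every point of $\prod_{i\in I_1\cup I_2}U_{i,v}$ can be completed to a solution of $\Phi=b'$ in $\prod_iU_{i,v}$. We put
$$
U_i=\prod_{v\in T\smallsetminus\{v_0\}}U_{i,v}\times\prod_{v\notin T}G(\sO_v).
$$

\emph{Step 2.} By strong approximation for $G$, choose $\gamma_i\in G(k)$, $i\in I_2$, with $\gamma_i^0\in U_i$ and such that $\Phi_{I_2}$ is smooth at this point. Then $\Phi_{I_2}$ is smooth at its reduction modulo $v$ for all $v\notin T$ outside a finite set $T'$. Put $b''=b'-\Phi_{I_2}(\gamma)$.

\emph{Step 3.} Let $\sW$ be the open set given by Theorem \ref{thm:sums} for $I_1$. Since $V(k)$ is dense in $V^0$, there is $y\in V(k)$ with $y^0\in\sW$, and then $y\in\Sigma(I_1)$. By Step 1 and Corollary \ref{cor:integral}, the equation $\Phi_{I_3}=b''-L(y)$ has a solution in $\prod_{i\in I_3}U_i$ at whose reductions modulo all $v\notin T$ the map $\Phi_{I_3}$ is smooth. The set $L(\sW)$ is open in $(\A^{v_0})^r$. Approximating this solution, we find $\gamma_i\in G(k)$, $i\in I_3$, with $\gamma_i^0\in U_i$, such that $\Phi_{I_3}$ is smooth at the reductions modulo $v\in T'$ and
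$$
b''-\Phi_{I_3}(\gamma)\in L(\sW).
$$

\emph{Step 4.} The fibre of $L|_V$ over $b''-\Phi_{I_3}(\gamma)$ is an affine space over $k$, and its set of $\A^{v_0}$-points meets $\sW$. So it has a $k$-point $y'$ with $y'^0\in\sW$. By Theorem \ref{thm:sums}, $y'=\sum_{i\in I_1}\gamma_iw_i$ with $\gamma_i\in G(k)$ and $\gamma_i^0\in U_i$.

We have now defined all coordinates of $\gamma$, and $\Phi(\gamma)=b'$. For $v\notin T$ the map $\Phi$ is smooth at the reduction of $\gamma$. This is ensured by $I_3$ if $v\in T'$, and by $I_2$ otherwise.
\end{proof}

\begin{subsec}
\emph{Proof of Main Theorem \ref{thm:main}.}
Let $y=(y_i)\in Y(\A)$ be orthogonal to $\Br_X(Y)$. Then $y_i\in X_i(\A)$ is orthogonal to $\Br(X_i)$. By Proposition \ref{prop:orbits}, $y_i=g_ix_i$ with $g_i\in G(\A)$ and $x_i\in X_i(k)$. Form $Z=G^m\times_XY$ with these points $x_i$. Then $g=(g_i)$ lies in $Z(\A)$ and maps to $y$. By Theorem \ref{thm:group}, the point $g^0$ is a limit of points of $Z(k)$. Hence $y^0$ is a limit of points of $Y(k)$.

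Conversely, let $y^0$ lie in the closure of $Y(k)$. Its orbit under $(G^0)^m$ is open in $X^0$, so it contains $x^0$ for some $x\in Y(k)$. The point $(x_0,y^0)\in Y(\A)$ lies in $G(\A)^mx$, so it is orthogonal to $\Br_X(Y)$ by Proposition \ref{prop:orbits}. \qed
\end{subsec}

\section{The Manin obstruction to weak approximation}

Here we use the fact that the number $m_0$ of case (a) does not depend on $v_0$.

\begin{subsec}
\emph{Proof of Theorem \ref{thm:weak}.}
One implication is trivial. Let $y\in Y(k_T)$ lie in the closure of $X(k)$. The orbits of $G(k_T)^m$ in $X(k_T)$ are open, so $y=gx$ with $g\in G(k_T)^m$ and $x\in X(k)$. Form $Z$ as in \ref{subsec:linear}; then $g\in Z(k_T)$.

As in the proof of Theorem \ref{thm:group}, there is a module $V$ with $L(V)=k^r$ which admits a $t_1$-block and a $t_2$-block. Every place $v\notin T$ is finite and isotropic. Corollary \ref{cor:local}, with $v$ in the role of $v_0$, shows that $Z(k_v)\ne\emptyset$. Corollary \ref{cor:integral} shows that $Z$ has integral points at almost all places. Thus $g$ extends to a point of $Z(\A)$. Choose any $v_0\notin T$. By Theorem \ref{thm:group}, $g$ lies in the closure of $Z(k)$, and hence $y$ lies in the closure of $Y(k)$. \qed
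\end{subsec}

\begin{subsec}
\emph{Proof of Theorem \ref{thm:intro-weak}.}
The Brauer group of a smooth compactification does not depend on the compactification. We may therefore choose smooth compactifications such that each projection $Y\to X_i$ extends to a morphism $Y^c\to X_i^c$. If $y\in\prod_vY(k_v)$ is orthogonal to $\Br(Y^c)$, then $y_i$ is orthogonal to $\Br(X_i^c)$. By Borovoi's theorem \cite{B96} for homogeneous spaces with connected stabilizers, $y_i$ lies in the closure of $X_i(k)$ in $\prod_vX_i(k_v)$. We conclude by applying Theorem \ref{thm:weak} to every sufficiently large $T$. \qed
\end{subsec}

\begin{remark}
The last proof uses only that $X_i(k)$ is dense in the Brauer--Manin set of $X_i^c$. So Theorem \ref{thm:intro-weak} extends to any class of stabilizers for which this is known. For finite solvable stabilizers, see Demeio's recent work \cite{De}.
\end{remark}

\end{document}
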